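# Periodic twists of GL₃-automorphic forms: the exponent 2/3 for every modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda(1,n)$ be the Hecke eigenvalues of a cusp form $\pi$ for $\mathrm{SL}_3(\mathbf Z)$, and let $K$ be a $q$-periodic function with bounded Fourier transform. We prove that smooth sums of $\lambda(1,n)K(n)$ of length $X$ are $\ll X^\varepsilon(q^{1/6}X^{5/6}+q^{1/2}X^{3/5})$, for every modulus $q$. At $X=q^{3/2}$ this saves $q^{1/12}$, where Kowalski, Lin, Michel and Sawin saved $q^{1/36}$ for prime $q$. It follows that $L(\frac12+it,\pi\otimes\chi)\ll (q(1+|t|))^{2/3+\varepsilon}$ for every primitive character $\chi$ modulo $q$. For prime $q$ we also extend the range of power cancellation from $X\ge q^{4/3+\eta}$ to $X\ge q^{6/5+\eta}$.

## 1. Introduction

Fix a cuspidal Hecke eigenform $\pi$ for $\mathrm{SL}_3(\mathbf Z)$ with normalized coefficients $\lambda(m,n)$. Write $e(x)=e^{2\pi ix}$ and $e_c(x)=e(x/c)$. For a $q$-periodic function $K$ put
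$$\widehat K(a)=q^{-1/2}\sum_{n\bmod q}K(n)e_q(an),\qquad S_V(K,X)=\sum_{n\ge1}\lambda(1,n)K(n)V(n/X).$$
Here $V$ is smooth and, for some $Z\ge1$,
$$\operatorname{supp}V\subset(1,2),\qquad V^{(j)}\ll_j Z^j\quad(j\ge0).\tag{1}$$
We write $\widehat V(y)=\int V(x)e(-xy)\,dx$. Implied constants may depend on $\pi$, on $\varepsilon$ and on the constants in the bounds assumed for test functions.

### Previous results

Kowalski, Lin, Michel and Sawin [KLMS] proved that, for $q$ prime and $Z^{2/3}q^{4/3}\le X\le Z^{-2}q^2$,
$$S_V(K,X)\ll\|\widehat K\|_\infty Z^{10/9}q^{2/9+\varepsilon}X^{5/6}.\tag{2}$$
To my knowledge this is still the best result for general $K$. Lin and Michel [LM] recently treated moduli with a prime factor $q_0\asymp q^{2/5}$, when $K$ factors and its component modulo $q_0$ is a suitable trace function. They save $q^{3/40}$ at $X=q^{3/2}$ and obtain cancellation for $X\ge q^{6/5+\eta}$.

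The case $K=\chi$ is the subconvexity problem $L(\frac12,\pi\otimes\chi)\ll q^{3/4-\delta+\varepsilon}$. For general $\pi$ the following is known.

* For prime $q$ the problem was solved by Munshi [Mu]. Holowinsky and Nelson [HN] obtained $\delta=1/36$, and Sharma [Sh] obtained $\delta=1/32$. Hybrid bounds in $q$ and $t$ with these exponents are due to Lin [Li] and to Huang and Xu [HX].
* The value $\delta=3/40$ is known for powers of a fixed prime [SZ] and for the moduli of [LM].

### New results

**Theorem 1.** *Let $q\ge1$ be any integer, let $K$ be $q$-periodic, let $V$ satisfy (1), and put $Q=qZ$. For all $X\ge1$,*
$$S_V(K,X)\ll\|\widehat K\|_\infty\,Z^{1/2}X^\varepsilon\bigl(Q^{1/6}X^{5/6}+Q^{1/2}X^{3/5}\bigr).$$
*If $X\le Q^{8/5}$ and $\|\widehat V\|_\infty\ll Z^{-1/2}$, the factor $Z^{1/2}$ may be omitted.*

This improves (2) by at least $q^{1/30}$ throughout the range of (2), and by at least $q^{1/18}$ when $X\ge Q^{10/7}$. For $Z=1$ it gives
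$$S_V(K,q^{3/2})\ll\|\widehat K\|_\infty\, q^{3/2-1/12+\varepsilon}.$$

**Corollary 2.** *For every primitive Dirichlet character $\chi$, of any conductor $q$, and every real $t$,*
$$L(\tfrac12+it,\pi\otimes\chi)\ll\bigl(q(1+|t|)\bigr)^{2/3+\varepsilon}.$$

Thus $\delta=1/12$ is admissible for all moduli. Stronger bounds for these $L$-values are known when $\pi$ is self-dual [Bl, GHLN], and in the $t$-aspect alone [ALM].

**Theorem 3.** *For every $\eta>0$ there is $\delta>0$ such that, if $q$ is prime, $Z=1$ and $X\ge q^{6/5+\eta}$, then $S_V(K,X)\ll_\eta\|\widehat K\|_\infty X^{1-\delta}$.*

Theorem 1 comes from an $L^1$ bound for additive twists. Let $U$ be smooth and supported in $[1/2,3]$, with $U^{(j)}\ll_j1$. Put
$$F(x)=\sum_n\lambda(1,n)e(nx)U(n/X).$$

**Theorem 4.** *For all $q,Z,X\ge1$, with $Q=qZ$,*
$$\sum_{a\bmod q}\int_{-Z}^{Z}\Bigl|F\Bigl(\frac aq+\frac yX\Bigr)\Bigr|\,dy\ll X^\varepsilon\bigl(Q^{2/3}X^{5/6}+QX^{3/5}+X^{5/4}\bigr).$$

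### The method

Take $Z=1$ and $H=X/q$. As in [HN, KLMS], and in the spirit of Jutila's circle method [Ju], we approximate $a/q$ by fractions $p\bar q/(r\ell)$. Here $p\asymp P$ and $\ell\asymp L$ are primes and $r\ell\asymp C=PH$. If $C^2=X\Delta$, a typical $a$ has about $\Delta$ such approximations. The argument of those papers gives, roughly,
$$|S_V(K,X)/X|^2\ll \Delta^{-1}+\Delta/L+(CL)^{1/2}/H.$$
We make two improvements.

First, we save a further factor $\min(P^{1/2},L)$ in the last term (§3). The idea of exploiting the sum over the moduli after Poisson summation comes from the $t$-aspect work of Aggarwal, Leung and Munshi [ALM] and of Dasgupta, Leung and Young [DLY]. We implement it with a variant of the Bombieri–Iwaniec double large sieve [BI] and a spacing estimate that is uniform in $q$.

Second, we use all dyadic values of $\Delta$, and treat each $a$ at a scale where it has just become well approximated (§5). Only a proportion of about $1/\Delta$ of the residues is treated at scale $\Delta$. This offsets the cost of the larger denominators, so that in effect $\Delta=1$ and the term $\Delta^{-1}$ disappears.

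In the main range what remains is $1/L+(L/H)^{1/2}$, whose minimum is of order $H^{-1/3}$.

## 2. Standard tools

We may assume that $X$ is large. We write $A\lesssim B$ if $A\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. In §§2–4 all parameters are at most a fixed power of $X$. A star restricts a sum to invertible residues. Fix an even Schwartz function $w\ge0$ with $w\ge1$ on $[-2,2]$ and $\operatorname{supp}\widehat w\subset[-1,1]$.

The Rankin–Selberg bound and the Hecke relation $\lambda(n,d)=\sum_{f\mid(n,d)}\mu(f)\lambda(n/f,1)\lambda(1,d/f)$ give
$$\sum_{d\le D}\sum_{n\le N}|\lambda(n,d)|^2\ll(DN)^{1+\varepsilon}.\tag{3}$$

Let $S(a,b;c)=\sum^*_{x\bmod c}e_c(ax+b\bar x)$ and $\mathrm{Kl}(n;c)=c^{-1/2}S(n,1;c)$. These sums are real, and Weil's bound gives $S(a,b;c)\lesssim(a,b,c)^{1/2}c^{1/2}$. If $(ab,c)=1$ and $\psi$ is a character to a squarefree modulus dividing $c$, then also
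$$\sum_{x\bmod c}^*\psi(x)e_c(ax+b\bar x)\lesssim c^{1/2}.\tag{4}$$
Indeed, the sum factors over prime powers. For primes the bound is Weil's. For higher prime powers the character is imprimitive, and the sum is at most four times the square root of the modulus; see [KL, Props. 9.7, 9.8] and [DLY, §2.6].

**Lemma 5.** *Let $(b,c)=1$. Let $W$ be smooth and supported in $[1/2,3]$, with $W^{(j)}\ll_jZ^j$ and Mellin transform $\widetilde W$. Let $N\ge X^{\varepsilon-1}(cZ)^3$, and put $a_{d,t}(n)=\lambda(n,d)n^{-1/2-it}\mathbf 1_{n\le N/d^2}$. Then*
$$\sum_n\lambda(1,n)e_c(bn)W\Bigl(\frac nX\Bigr)\ll X^{1/2}\sum_\pm\sum_{d\mid c}d^{-1/2}\int_{\mathbf R}|\widetilde W(\tfrac12-it)|\,\Bigl|\sum_na_{d,t}(n)\mathrm{Kl}\Bigl(\pm\bar bn;\frac cd\Bigr)\Bigr|\,dt+X^{-100}.$$

*Proof.* By the Voronoi formula ([MS]; see [KLMS, §4]), the left side equals
$$c^{3/2}\sum_\pm\sum_{d\mid c}\sum_{n\ge1}\frac{\lambda(n,d)}{nd^{3/2}}\mathrm{Kl}\Bigl(\pm\bar bn;\frac cd\Bigr)\Psi_\pm\Bigl(\frac{d^2nX}{c^3}\Bigr),$$
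where
$$\Psi_\pm(x)=\frac1{2\pi i}\int_{(2)}x^{1-s}\mathcal G_\pm(s)\widetilde W(1-s)\,ds.$$
The functions $\mathcal G_\pm$ are fixed linear combinations of the gamma quotients in the functional equations of the even and odd twists of $\pi$. They are holomorphic for $\Re s\ge1/2$. By Stirling's formula they are $\ll(1+|\Im s|)^{3\Re s-3/2}$ in vertical strips of that half-plane.

Moving the contour to the right gives $\Psi_\pm(x)\ll_AZ^{5/2}(Z^3/x)^A$, so the terms with $d^2n>N$ are negligible. In the other terms, move the contour to $\Re s=1/2$. ∎

The norm $\omega_d=\|a_{d,t}\|_2$ does not depend on $t$. By (3), $\sum_{d\le D}\omega_d^2\lesssim D$. Hence
$$\omega_d\lesssim d^{1/2},\qquad\sum_{d\le D}\omega_d\lesssim D.\tag{5}$$

## 3. A mean-square bound for Kloosterman sums

**Lemma 6.** *Let $P,L,J\ge1$, let $\mathcal P$ be a set with $O(P)$ elements, and let $\mathcal L\subset[L,2L]\cap\mathbf Z$. Let $\theta:\mathcal P\times\mathcal L\to\mathbf R/\mathbf Z$ satisfy*
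$$\#\{\ell\in\mathcal L:\|\theta(p,\ell)-\theta(p',\ell)\|\le1/L\}\le J\qquad\text{whenever }p\ne p'.$$
*Let $\alpha,\beta:\mathcal P\times\mathcal L\to\mathbf C$ be bounded by $1$, with $\|\alpha\|_2^2,\|\beta\|_2^2\le\Gamma$. Then*
$$\sum_{p_1,p_2}\Bigl|\sum_{\ell_1\ne\ell_2}\alpha(p_1,\ell_1)\beta(p_2,\ell_2)\,e\bigl(\ell_2\theta(p_1,\ell_1)+\ell_1\theta(p_2,\ell_2)\bigr)\Bigr|^2\ll L^3\Gamma+J^2P^2L^2.$$

*Proof.* Including the terms $\ell_1=\ell_2$ changes each inner sum by $O(L)$, so we may include them. Define matrices with rows indexed by $\mathcal P$ and columns by $\mathbf Z^2$:
$$A(p;k_1,k_2)=\alpha(p,k_1)e(k_2\theta(p,k_1))\sqrt{\frac{w(k_2/L)}{w(k_1/L)}}\qquad(k_1\in\mathcal L),$$
$$B(p;k_1,k_2)=\beta(p,k_2)e(k_1\theta(p,k_2))\sqrt{\frac{w(k_1/L)}{w(k_2/L)}}\qquad(k_2\in\mathcal L).$$
All other entries are zero. In terms of the Hilbert–Schmidt norm, the quantity to be bounded is
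$$\|AB^{T}\|^2=\operatorname{tr}(A^*A\,B^T\overline B)\le\|AA^*\|\,\|BB^*\|.$$
We have
$$AA^*(p,p')=\sum_{\ell\in\mathcal L}\frac{\alpha(p,\ell)\overline{\alpha(p',\ell)}}{w(\ell/L)}\sum_{k\in\mathbf Z}w(k/L)\,e\bigl(k(\theta(p,\ell)-\theta(p',\ell))\bigr).$$
By Poisson summation the inner sum is $O(L)$, and it vanishes unless $\|\theta(p,\ell)-\theta(p',\ell)\|\le1/L$. So the off-diagonal entries are $O(JL)$. The squares of the diagonal entries sum to
$$\ll L^2\sum_p\Bigl(\sum_\ell|\alpha(p,\ell)|^2\Bigr)^2\ll L^3\Gamma.$$
Thus $\|AA^*\|^2\ll L^3\Gamma+J^2P^2L^2$, and the same holds for $B$. ∎

From now on, given $q$ and parameters $P,L\ge1$ and $R>0$, we put
$$\mathcal P=\{p\in[P,2P]\text{ prime}:p\equiv1\ (4),\ p\nmid q\},\qquad\mathcal L=\{\ell\in[L,2L]\text{ prime}:\ell\equiv3\ (4),\ \ell\nmid q\}.$$
A triple $\tau=(p,\ell,r)$ is *admissible* if $p\in\mathcal P$, $\ell\in\mathcal L$, $R/2\le r\le6R$ and $(r,p\ell q)=1$.

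**Proposition 7.** *Let $q$ be a nonzero integer and $N\ge1$. Let $\gamma(p,\ell,r)$ be complex numbers bounded by $1$ and supported on admissible triples, and put $\Gamma=\sum|\gamma|^2$. Then*
$$\sum_r\sum_{n\le N}\Bigl|\sum_{p,\ell}\gamma(p,\ell,r)\mathrm{Kl}(q\bar pn;r\ell)\Bigr|^2\lesssim(N+RL)\Bigl(1+\frac P{RL}\Bigr)\Gamma+\Gamma^{1/4}R^{5/4}P^{5/4}L^{11/4}+R^{3/2}P^2L^2.$$

*Proof.* Put $\Gamma_r=\sum_{p,\ell}|\gamma(p,\ell,r)|^2\ll PL$. Majorize the sum over $n$ by $\sum_{n\in\mathbf Z}w(n/N)$ and open the square. For $c=r\ell$ we have
$$\mathrm{Kl}(q\bar pn;c)=c^{-1/2}\sum^*_{x\bmod c}e_c(nx+q\overline{px}).$$

*Step 1: the terms $\ell_1=\ell_2$.* For fixed $r$ and $\ell$, periodicity and orthogonality bound these by
$$\ll\Bigl(1+\frac Nc\Bigr)\sum_{x\bmod c}\Bigl|\sum_p\gamma(p,\ell,r)e_c(q\bar px)\Bigr|^2\le(c+N)\Bigl(1+\frac Pc\Bigr)\sum_p|\gamma(p,\ell,r)|^2.$$
This gives the first term of the proposition.

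*Step 2: Poisson summation.* For $\ell_1\ne\ell_2$,
$$\sum_nw\Bigl(\frac nN\Bigr)\mathrm{Kl}(q\bar p_1n;r\ell_1)\mathrm{Kl}(q\bar p_2n;r\ell_2)=\frac N{r\sqrt{\ell_1\ell_2}}\sum_m\widehat w\Bigl(\frac{mN}{r\ell_1\ell_2}\Bigr)\mathcal C(m),\tag{6}$$
where
$$\mathcal C(m)=\sum^*_{\substack{x_1\bmod r\ell_1,\ x_2\bmod r\ell_2\\x_1\ell_2+x_2\ell_1\equiv m\ (r\ell_1\ell_2)}}e_{r\ell_1}(q\overline{p_1x_1})\,e_{r\ell_2}(q\overline{p_2x_2}).$$
This sum is empty unless $(m,\ell_1\ell_2)=1$. So only $0<|m|\le24RL^2/N$ contribute.

Fix such an $m$ and fix $r$. Discard the $p$ dividing $r$ and the $\ell$ dividing $mr$, which contribute nothing. Write $r=r_0r_1$ with $r_0\mid m^\infty$ and $(r_1,m)=1$.

*Step 3: evaluation of $\mathcal C(m)$.* We use the Chinese remainder theorem. Modulo $\ell_1$ the congruence forces $x_1\equiv m\bar\ell_2$, and similarly modulo $\ell_2$. Modulo $r$, put $u=x_1\ell_2$, $v=x_2\ell_1$ and $z=\ell_2\bar\ell_1$. Then
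$$\mathcal C(m)=e_{\ell_1}(q\ell_2\overline{p_1mr})\,e_{\ell_2}(q\ell_1\overline{p_2mr})\,G_0(z)G_1(z),$$
where
$$G_i(z)=\sum^*_{\substack{u,v\bmod r_i\\u+v\equiv m}}e_{r_i}(b_1z\bar u+b_2\bar z\bar v),\qquad b_j\equiv q\,\overline{p_j(r/r_i)}\pmod{r_i}.$$

In $G_1$ substitute $x=zv\bar u$. This is a bijection onto the units $x$ for which $1+x\bar z$ is also a unit. We have $z\bar u=\bar m(z+x)$ and $\bar z\bar v=\bar m(\bar z+\bar x)$. Therefore
$$G_1(z)=e_{r_1}\bigl(\bar m(b_1z+b_2\bar z)\bigr)T(z),\qquad T(z)=\sum^*_{\substack{x\bmod r_1\\(1+x\bar z,r_1)=1}}e_{r_1}\bigl(\bar m(b_1x+b_2\bar x)\bigr).$$
Recombining the exponentials gives
$$\mathcal C(m)=e\bigl(\ell_2\theta(p_1,\ell_1)+\ell_1\theta(p_2,\ell_2)\bigr)G_0(z)T(z),\qquad\theta(p,\ell)=\frac{q\,\overline{pmr_0}}{r_1\ell},\tag{7}$$
where the inverse is taken modulo $r_1\ell$.

*Step 4: spacing.* Let $p\ne p'$, and suppose that $\|\theta(p,\ell)-\theta(p',\ell)\|\le1/L$. Then some integer $j$ with $|j|\le2r_1$ satisfies
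$$q(p'-p)-jmr_0pp'\equiv0\pmod{r_1\ell}.$$
Since $(mr_0pp',r_1)=1$, the congruence modulo $r_1$ leaves at most five values of $j$, and these do not depend on $\ell$. For each of them the left side is a nonzero integer, because $p\nmid q(p'-p)$. It therefore has $O(\log X)$ prime factors $\ell$. So Lemma 6 applies to $\theta$ with $J\ll\log X$.

*Step 5: separating $\ell_1$ from $\ell_2$.* Möbius inversion and orthogonality give
$$T(z)=\sum_{f\mid r_1}\frac{\mu(f)}{\phi(f)}\sum_{\psi\bmod f}\psi(-z)\sum^*_{x\bmod r_1}\overline\psi(x)e_{r_1}\bigl(\bar m(b_1x+b_2\bar x)\bigr).\tag{8}$$
By (4), the innermost sum is $\lesssim r_1^{1/2}$, uniformly in $p_1,p_2$.

Next write $G_0(z)=\sum_{\chi\bmod r_0}g_{p_1,p_2}(\chi)\chi(z)$. Parseval's identity and Weil's bound give, with $v=m-u$ and $v'=m-u'$,
$$\sum_\chi|g_{p_1,p_2}(\chi)|^2=\frac1{\phi(r_0)}\sum_{u,u'}S\bigl(b_1(\bar u-\bar u'),b_2(\bar v-\bar v');r_0\bigr)\lesssim r_0^{-1/2}\sum_{u,u'}(u-u',r_0)^{1/2}\lesssim r_0^{3/2}.\tag{9}$$

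Finally, $L(\ell_1\ell_2)^{-1/2}\widehat w(mN/(r\ell_1\ell_2))$ is a smooth function of $\log(\ell_1\ell_2/L^2)\in[0,\log4]$, with uniformly bounded derivatives. It can therefore be written as $\int h(t)(\ell_1\ell_2)^{it}dt$ with $\int|h|\ll1$.

*Step 6: summation.* Insert these three expansions in (6) and (7). For fixed $t,\psi,\chi$, the sum over $\ell_1\ne\ell_2$ is an inner sum of the type in Lemma 6, with $|\alpha|,|\beta|\le|\gamma(\cdot,\cdot,r)|$. Call it $\mathcal B_\chi(p_1,p_2)$. By Cauchy–Schwarz, (9) and Lemma 6,
$$\sum_{p_1,p_2}\sum_{\chi\bmod r_0}|g_{p_1,p_2}(\chi)\mathcal B_\chi(p_1,p_2)|\lesssim(P^2r_0^{3/2})^{1/2}\bigl(r_0(L^3\Gamma_r+P^2L^2)\bigr)^{1/2}.$$
By (8), the sum over $f$ and $\psi$ costs a factor $\lesssim r_1^{1/2}$. So the pair $(r,m)$ contributes
$$\lesssim\frac N{RL}\,R^{1/2}r_0^{3/4}P\bigl(L^{3/2}\Gamma_r^{1/2}+PL\bigr).$$

For fixed $m\neq0$, Rankin's trick gives
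$$\sum_{r\le6R}r_0\le6R\,\#\{k\le6R:k\mid m^\infty\}\lesssim R.$$
Hölder's inequality then gives
$$\sum_rr_0^{3/4}\Gamma_r^{1/2}\le\Bigl(\sum_rr_0\Bigr)^{3/4}\Bigl(\sum_r\Gamma_r^2\Bigr)^{1/4}\lesssim R^{3/4}(PL\Gamma)^{1/4}.$$
There are $O(RL^2/N)$ values of $m$. Hence the terms $\ell_1\ne\ell_2$ contribute
$$\lesssim LR^{1/2}P\bigl(L^{3/2}R^{3/4}(PL\Gamma)^{1/4}+RPL\bigr),$$
as required. ∎

## 4. Additive twists at factorable fractions

For $k=1,2$ put
$$F_k(x)=\max_\pm\sup_{|\beta|\le k/X}|F(\pm x+\beta)|.$$
To an admissible triple $\tau=(p,\ell,r)$ attach the reduced fraction $x_\tau=p\bar q/(r\ell)\in\mathbf R/\mathbf Z$, where $\bar q$ is the inverse modulo $r\ell$.

**Proposition 8.** *Put $C=RL$, and assume $P\le C$ and $X\le C^2$. Let $0\le\gamma_\tau\le1$ be weights on admissible triples with $\sum_\tau\gamma_\tau\le\rho PLR$. Then*
$$\frac1{PLR}\sum_\tau\gamma_\tau F_2(x_\tau)\lesssim(X\mathcal M)^{1/2},\qquad\mathcal M=\frac{\rho\,C^3}{XPL}+\rho^{1/4}\Bigl(\frac{CL}P\Bigr)^{1/2}+R^{1/2}+\frac{R^3}X.$$

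*Proof.* Apply Lemma 5 with $W(x)=U(x)e(\beta Xx)$, $Z=1$ and $N=X^{\varepsilon-1}(12C)^3\ge C$. We have $\widetilde W(\frac12-it)\ll(1+t^2)^{-1}$ uniformly for $|\beta|\le2/X$. So it suffices to show, for each $t$ and each sign, that
$$\sum_\tau\gamma_\tau\sum_{d\mid r\ell}d^{-1/2}\Bigl|\sum_na_{d,t}(n)\mathrm{Kl}(\pm q\bar pn;r\ell/d)\Bigr|\lesssim PLR\,\mathcal M^{1/2}.\tag{10}$$

Suppose first that $d=\ell d'$ with $d'\mid r$. By Weil's bound and Cauchy–Schwarz, the sum over $n$ is $\lesssim\omega_dN^{1/2}/d$. Given $d$, there are $\lesssim PRL/d$ triples of this kind. By (5), these terms contribute
$$\lesssim PLR\,N^{1/2}\sum_{d\ge L}\omega_dd^{-5/2}\lesssim PLR\,(N/L^3)^{1/2}\lesssim PLR\,(R^3/X)^{1/2}.$$

In the other terms $d\mid r$, and we may assume $d^2\le N$. Fix $d$, and remove the absolute values by multiplying each $\gamma_\tau$ by a complex number of modulus one. Cauchy–Schwarz in $(r/d,n)$ bounds the contribution of $d$ by
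$$\ll d^{-1/2}\omega_d(R/d)^{1/2}\mathcal D^{1/2}.$$
Here $\mathcal D$ is a sum as in Proposition 7, with $(q,R,N)$ replaced by $(\pm q,R/d,N/d^2)$ and with $\Gamma\le\rho PLR$. Since $(N/d^2+C/d)(1+Pd/C)\le4N$, we obtain
$$\mathcal D\lesssim\rho NPLR+\rho^{1/4}R^{3/2}P^{3/2}L^3+R^{3/2}P^2L^2\lesssim R(PL)^2\mathcal M.$$
By (5) we have $\sum_d\omega_d/d\lesssim1$, and (10) follows. ∎

## 5. Proof of Theorem 4

By (3), $\int_0^1|F|^2\lesssim X$. The intervals $|x-a/q|\le Z/X$ cover each point of $\mathbf R/\mathbf Z$ at most $1+2Q/X$ times. So if $Q>X$, Cauchy–Schwarz bounds the left side of Theorem 4 by $\lesssim QX^{1/2}$, which suffices.

Assume now that $Q\le X$, and put $H=X/Q$. Give
$$\Omega=(\mathbf Z/q\mathbf Z)^\times\times[H,2H]$$
the uniform probability measure $\mathbb P$, with expectation $\mathbb E$. For $(a,\xi)\in\Omega$ set
$$x=x(a,\xi)=\frac aq+\frac1{q\xi}.$$

**Proposition 9.** *Let $\sigma=\max\bigl(1,\min(H^{1/3},HX^{-1/5},Q^2/X)\bigr)$. Then $\mathbb EF_1(x)\lesssim(XH/\sigma)^{1/2}$.*

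### 5.1. A mean square

Sobolev's inequality on intervals of length $2/X$ gives
$$\int_0^1F_1^2\ll\int_0^1(|F|^2+X^{-2}|F'|^2)\lesssim X.$$
The map $x:\Omega\to\mathbf R/\mathbf Z$ is injective, and $|d\xi|\le4qH^2|dx|$. Hence
$$\mathbb EF_1(x)^2\lesssim XH.\tag{11}$$
This proves Proposition 9 when $\sigma\le(\log X)^6$. We assume from now on that $\sigma>(\log X)^6$.

### 5.2. Covering at one scale

For $1\le\Delta\le\sigma$ choose
$$C=(X\Delta)^{1/2},\qquad P=\frac CH,\qquad L=\frac13\Bigl(\frac{H\Delta}\sigma\Bigr)^{1/2},\qquad R=\frac CL=3(Q\sigma)^{1/2}.$$
Since $\sigma\le Q^2/X$ and $\sigma^3\le H$, we have
$$PLR=Q\Delta,\qquad 4L^2<H,\qquad P\ge(\Delta\sigma)^{1/2}\ge\Delta,\qquad L\ge\sigma/3\ge\Delta/3.\tag{12}$$
In particular $P,L\ge(\log X)^3$. As $q$ has $O(\log X)$ prime factors, $|\mathcal P|\gg P/\log X$ and $|\mathcal L|\gg L/\log X$.

Fix a smooth $g\ge0$ supported in $[0,1]$ with $\int g=1$. For $\tau=(p,\ell,r)\in\mathcal P\times\mathcal L\times\mathbf Z$ put
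$$\nu_\tau(a,\xi)=\mathbf 1_{ar\ell\equiv-p\ (q)}\;g\Bigl(\frac ZH\Bigl(\frac{r\ell}p-\xi\Bigr)\Bigr).$$
The congruence forces $(r,q)=1$ and determines $a$. Therefore
$$\mathbb E\nu_\tau\le\frac1{\phi(q)Z}.\tag{13}$$

Suppose that $\nu_\tau(a,\xi)\ne0$. Then $\xi\le r\ell/p\le\xi+H/Z$, and so $R/2\le r\le6R$. Thus $\tau$ is admissible unless $p\mid r$ or $\ell\mid r$. If it is admissible, the integer $b=(ar\ell+p)/q$ is congruent to $p\bar q$ modulo $r\ell$. Hence
$$x_\tau=\frac aq+\frac p{qr\ell}.\tag{14}$$
It follows that $\|x-x_\tau\|\le(H/Z)/(qH^2)=1/X$, and therefore
$$F_1(x)\le F_2(x_\tau).\tag{15}$$

Let $\nu^*$ be the sum of $\nu_\tau$ over admissible $\tau$.

**Lemma 10.** *There is a number $\nu_0$ with $\Delta\lesssim\nu_0\ll\Delta$ such that the set $\mathcal A_\Delta=\{\nu_0/2\le\nu^*\le2\nu_0\}$ satisfies $\mathbb P(\Omega\setminus\mathcal A_\Delta)\lesssim1/\Delta$.*

*Proof.* The variance computation is modelled on those of [HN, KLMS]. Let $\nu$ be the sum of all the $\nu_\tau$, and put $\kappa=\kappa(p,\ell)=Hp/(Q\ell)\asymp R/Q$. Poisson summation over $r\equiv-p\overline{a\ell}\pmod q$ gives
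$$\nu(a,\xi)=\sum_{p,\ell}\kappa\sum_{h\in\mathbf Z}\widehat g(\kappa h)\,e_q(-hp\overline{a\ell})\,e\Bigl(-\frac{hp\xi}{q\ell}\Bigr).$$
Let $\nu_0=\sum_{p,\ell}\kappa$ be the contribution of $h=0$. It has the stated size by (12).

To bound $\mathbb E|\nu-\nu_0|^2$, extend the sum over $\bar a$ to all residues, majorize the integral by $\int_{\mathbf R}w(\xi/H)\,d\xi$, and open the square. A pair of terms survives only if
$$h_1p_1\ell_2\equiv h_2p_2\ell_1\pmod q\qquad\text{and}\qquad|h_1p_1\ell_2-h_2p_2\ell_1|\le q\ell_1\ell_2/H<q.$$
These conditions force $h_1p_1\ell_2=h_2p_2\ell_1\ne0$. Fixing $(h_1,p_1,\ell_2)$ and using the divisor bound, we get
$$\mathbb E|\nu-\nu_0|^2\lesssim\Bigl(\frac RQ\Bigr)^2PL\sum_{h\ne0}|h|^\varepsilon\Bigl(1+\frac{|h|R}Q\Bigr)^{-2}\lesssim\frac{PLR}Q=\Delta.$$

There are $\ll PLR(1/P+1/L)\ll Q$ non-admissible triples with $\nu_\tau\not\equiv0$. So $\mathbb E(\nu-\nu^*)\lesssim1$ by (13). By the inequalities of Chebyshev and Markov, both $|\nu-\nu_0|$ and $\nu-\nu^*$ are at most $\nu_0/4$ outside a set of measure $\lesssim1/\Delta$. ∎

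### 5.3. Combining the scales

*Proof of Proposition 9.* Let $\Delta$ run over the powers of $2$ in $[1,\sigma]$. Put $\Omega_1=\mathcal A_1$, and $\Omega_\Delta=\mathcal A_\Delta\setminus\mathcal A_{\Delta/2}$ for $\Delta\ge2$. Lemma 10 gives $\mathbb P(\Omega_\Delta)\lesssim1/\Delta$.

The union of the $\Omega_\Delta$ contains every $\mathcal A_\Delta$, so its complement has measure $\lesssim1/\sigma$. By Cauchy–Schwarz and (11), this complement contributes $\lesssim(XH/\sigma)^{1/2}$ to $\mathbb EF_1(x)$.

Now fix $\Delta$, with the parameters of §5.2. For admissible $\tau$ put
$$\gamma_\tau=\phi(q)Z\,\mathbb E(\mathbf 1_{\Omega_\Delta}\nu_\tau).$$
By (13), $0\le\gamma_\tau\le1$. Since $\nu^*\le2\nu_0$ on $\Omega_\Delta$,
$$\sum_\tau\gamma_\tau\le2Q\nu_0\,\mathbb P(\Omega_\Delta)\lesssim Q=PLR/\Delta.$$
Since $\nu^*\ge\nu_0/2$ on $\Omega_\Delta$, (15) gives
$$\mathbb E\bigl(\mathbf 1_{\Omega_\Delta}F_1(x)\bigr)\le\frac2{\nu_0\phi(q)Z}\sum_\tau\gamma_\tau F_2(x_\tau)\lesssim\frac1{PLR}\sum_\tau\gamma_\tau F_2(x_\tau).$$

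Proposition 8 applies with $\rho\lesssim1/\Delta$. Using $C^2=X\Delta$ and $C/P=H$, we find
$$\mathcal M\lesssim\frac HL+\frac{(HL)^{1/2}}{\Delta^{1/4}}+R^{1/2}+\frac{R^3}X\ll\frac H\sigma\left[\Bigl(\frac{\sigma^3}H\Bigr)^{1/2}+\Bigl(\frac{\sigma^3}H\Bigr)^{1/4}+\Bigl(\frac{X\sigma^5}{H^5}\Bigr)^{1/4}+\Bigl(\frac{X\sigma^5}{H^5}\Bigr)^{1/2}\right].$$
Each term in the bracket is at most $1$, by the choice of $\sigma$. So each of the $O(\log X)$ sets $\Omega_\Delta$ contributes $\lesssim(XH/\sigma)^{1/2}$. ∎

*End of the proof of Theorem 4.* Substitute $|y|=X/(q\xi)$, and replace $a$ by $-a$ when $y<0$. This gives
$$\sum^*_{a\bmod q}\int_{Z/2\le|y|\le Z}\Bigl|F\Bigl(\frac aq+\frac yX\Bigr)\Bigr|dy\le2Q\,\mathbb EF_1(x)\lesssim X(Q/\sigma)^{1/2}.\tag{16}$$
When $Z=1$, the same bound holds for the integral over $|y|\le1$, by the definition of $F_1$. Moreover
$$X(Q/\sigma)^{1/2}\le Q^{2/3}X^{5/6}+QX^{3/5}+\min(XQ^{1/2},X^{3/2}Q^{-1/2})\le Q^{2/3}X^{5/6}+QX^{3/5}+X^{5/4}.$$
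The last expression increases with $Q$. Reduce each $a/q$ to lowest terms, and cover $[-Z,Z]$ by $[-1,1]$ and dyadic ranges. The theorem follows on summing (16) over the resulting $\lesssim1$ pairs $(q',Z')$, which satisfy $q'\mid q$ and $1\le Z'\le Z$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Normalize $\|\widehat K\|_\infty=1$. Fourier inversion gives
$$|S_V(K,X)|\le q^{-1/2}\sum_{a\bmod q}\Bigl|\sum_n\lambda(1,n)e_q(an)V(n/X)\Bigr|.\tag{17}$$

*The range $X<Q$.* By Parseval, $\sum_{n\le2X}|K(n)|^2\ll X+q$. Cauchy–Schwarz and (3) give $S_V(K,X)\lesssim(QX)^{1/2}$, which suffices for both assertions.

*The range $Q\le X\le Q^{8/5}$.* Choose $U$ equal to $1$ on $[1,2]$. The inner sum in (17) is then $\int\widehat V(y)F(a/q+y/X)\,dy$. By (1), the part with $|y|>ZX^\varepsilon$ is negligible. In this range $X^{5/4}\le Q^{2/3}X^{5/6}$, so Theorem 4 gives
$$S_V(K,X)\lesssim Z^{1/2}\|\widehat V\|_\infty\bigl(Q^{1/6}X^{5/6}+Q^{1/2}X^{3/5}\bigr)+1.$$
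Since always $\|\widehat V\|_\infty\ll1$, both assertions follow.

*The range $X>Q^{8/5}$.* Write $a/q=b/c$ in lowest terms, and apply Lemma 5 with $W=V$ and $N=X^{\varepsilon-1}Q^3$. Plancherel's theorem and the rapid decay for $|t|>ZX^\varepsilon$ give $\int|\widetilde V(\frac12-it)|\,dt\lesssim Z^{1/2}$. With $k=c/d$, orthogonality gives
$$\sum^*_{b\bmod c}\Bigl|\sum_na_{d,t}(n)\mathrm{Kl}(\pm\bar bn;k)\Bigr|^2\le d\sum_{x\bmod k}\Bigl|\sum_na_{d,t}(n)e_k(nx)\Bigr|^2\le(q+N)\omega_d^2.$$
By Cauchy–Schwarz in $b$, (5) and (17),
$$S_V(K,X)\lesssim(ZX)^{1/2}(q+N)^{1/2}\lesssim Z^{1/2}\bigl((qX)^{1/2}+Q^{3/2}\bigr).$$
This suffices, because $Q^{3/2}\le Q^{1/6}X^{5/6}$ in this range. ∎

*Proof of Corollary 2.* Put $Z=1+|t|$ and $Q=qZ$. The analytic conductor is $\ll Q^3$. The approximate functional equation [IK, Thm. 5.3, Prop. 5.4] and a smooth partition of unity give
$$L(\tfrac12+it,\pi\otimes\chi)\ll Q^\varepsilon\Bigl(1+\sup X^{-1/2}|S_V(\chi,X)|\Bigr).$$
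The supremum is over $1\le X\le Q^{3/2+\varepsilon}$ and over $V(x)=x^{-it}V_0(x)$, where $V_0$ is supported in $(1,2)$ and has uniformly bounded derivatives of each order. (The dual sums are complex conjugates of sums of this form.)

Such a $V$ satisfies (1), and $\|\widehat V\|_\infty\ll Z^{-1/2}$ by the second derivative test. Also $\|\widehat\chi\|_\infty=1$, since $\chi$ is primitive. The second assertion of Theorem 1 gives
$$X^{-1/2}S_V(\chi,X)\ll X^\varepsilon\bigl(Q^{1/6}X^{1/3}+Q^{1/2}X^{1/10}\bigr)\ll Q^{O(\varepsilon)}\bigl(Q^{2/3}+Q^{13/20}\bigr).$$
Since $13/20<2/3$, the corollary follows. ∎

## 7. Proof of Theorem 3

Theorem 1 covers $X\ge q^{13/10}$. So assume $q^{6/5+\eta}\le X\le q^{13/10}$, and in particular $\eta\le1/10$. Normalize $\|\widehat K\|_\infty=1$ and take $U=V$. Implied constants may now depend on $\eta$.

The restriction $4L^2<H$ used in Lemma 10 is too strong here. We avoid it by giving $r$ a short factor, a device borrowed from Matomäki and Radziwiłł [MR].

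Fix an integer $k\ge10/\eta$, and put
$$H=X/q,\qquad\Delta=q^{1/k},\qquad C=(X\Delta)^{1/2},\qquad P=C/H,\qquad L=q^{1/5},\qquad R=C/L.$$
Then $PLR=q\Delta$, $P\ge q^{7/20}$ and $R=q^{3/10}(H\Delta)^{1/2}\ge q^{2/5}\Delta$. Consider the quadruples of integers
$$p\in\mathcal P,\qquad\ell\in\mathcal L,\qquad\Delta<u\le2\Delta,\qquad R/\Delta<v\le2R/\Delta.$$
All four variables are less than $q$. For $q\nmid a$, let $\nu(a)$ count the quadruples with $a\ell uv\equiv-p\pmod q$. Its mean value $\nu_0$ satisfies $\Delta\lesssim\nu_0\ll\Delta$.

Let $A_1(\chi),\dots,A_4(\chi)$ be the averages of $\chi(p),\chi(\ell),\chi(u),\chi(v)$ over their ranges. Orthogonality gives
$$\frac1{q-1}\sum^*_{a\bmod q}\Bigl|\frac{\nu(a)}{\nu_0}-1\Bigr|^2=\sum_{\chi\ne\chi_0}|A_1A_2A_3A_4|^2.\tag{18}$$
The products $p\ell v$ and $u_1\cdots u_k$ both have size $\asymp q$. So orthogonality and the divisor bound give
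$$\sum_\chi|A_1A_2A_4|^2\lesssim1,\qquad\sum_\chi|A_3|^{2k}\lesssim1.$$
Burgess's bound $\sum_{Y<v\le2Y}\chi(v)\ll Y^{1/2}q^{3/16+\varepsilon}$ [IK, Ch. 12] gives $|A_4|^2\lesssim q^{-1/40}$ for $\chi\ne\chi_0$.

Put $\kappa=1/(80k)$. The characters with $|A_3|^2\le q^{-\kappa}$ contribute $\lesssim q^{-\kappa}$ to (18). There are $\lesssim q^{1/80}$ other characters, and together they contribute $\lesssim q^{-1/80}$. So (18) is $\lesssim q^{-\kappa}$.

The number of quadruples for which $\tau=(p,\ell,uv)$ is not admissible is $\lesssim q\Delta(1/P+1/L)$. By the inequalities of Chebyshev and Markov, there is a set $\mathcal E$ of $\lesssim q^{1-\kappa}$ residues, containing $0$, such that every $a\notin\mathcal E$ is represented by at least $\nu_0/2$ quadruples with admissible $\tau$.

For such a quadruple, (14) gives $\|x_\tau-a/q\|\le2P/(qC)=2/X$. Hence $|F(a/q)|\le F_2(x_\tau)$. Each triple determines $a$ and arises from $\lesssim1$ quadruples. So Proposition 8, with $\rho\ll1$, gives
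$$q^{-1/2}\sum_{a\notin\mathcal E}|F(a/q)|\lesssim q^{-1/2}\Delta^{-1}\sum_\tau F_2(x_\tau)\lesssim X(\mathcal M/H)^{1/2}.$$
Since $H\ge q^{1/5+\eta}$ and $\Delta\le q^{\eta/10}$,
$$\frac{\mathcal M}H\ll\frac\Delta L+\Bigl(\frac LH\Bigr)^{1/2}+\frac{q^{3/20}\Delta^{1/4}}{H^{3/4}}+\frac{\Delta^{3/2}}{q^{1/10}H^{1/2}}\ll q^{-\eta/2}.$$

Finally, $\sum_{a\bmod q}|F(a/q)|^2\lesssim X^2$ by orthogonality and (3). Therefore
$$q^{-1/2}\sum_{a\in\mathcal E}|F(a/q)|\lesssim Xq^{-\kappa/2}.$$
By (17), $S_V(K,X)\lesssim X(q^{-\eta/4}+q^{-\kappa/2})$. Since $X\le q^{13/10}$, the theorem follows. ∎
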